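\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumitem}
\setenumerate[1]{label=(\roman*)}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\step}[1]{\par\vspace*{1ex}\noindent\underline{#1}\hspace*{1ex}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Classification of singularities for the planar Stokes flow\\ driven by surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

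\begin{document}
\renewcommand{\refname}{Bibliography}
\maketitle

\begin{abstract}
We determine how a simply connected planar viscous drop, moving under surface tension, can lose its smoothness. For any smooth initial shape, either the drop converges exponentially to a disc, or it converges in finite time to a domain of the same area whose only singularities are finitely many points of self-contact and inward cusps of order at least $5/2$. In particular, it neither pinches off nor forms a corner. We prove that both kinds of singularities occur, so surface tension does not prevent the curvature from blowing up.
\end{abstract}

\section{Introduction}

We study here the following free boundary problem:
\begin{equation}\label{stokes}
\left\lbrace\begin{aligned}
-\Delta u+\nabla p&=0, & \dv u&=0 &&\text{in }\Omega(t),\\
(\nabla u+\nabla u^{T}-pI)\nu&=-\kappa\nu, & V&=u\cdot\nu &&\text{on }\partial\Omega(t),
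\end{aligned}\right.
\end{equation}
where $\Omega(t)\subset\mathbb{C}$ is a smooth Jordan domain, $\nu$ is its outer normal, $\kappa$ is the curvature (positive for a disc), and $V$ is the normal velocity of the boundary. This system describes a very viscous drop driven by capillarity alone, and it is the basic model of viscous sintering. Hopper \cite{Hopper} and Richardson \cite{Richardson} discovered that it has many explicit solutions, given by rational conformal maps. The triangular structure behind these solutions was clarified by Cummings, Howison and King \cite{CHK} and by Crowdy and Tanveer \cite{CT}.

We first recall what is known for general data. The velocity $u$ is determined by $\Omega(t)$ up to an infinitesimal rigid motion, so we identify solutions which differ by a moving rigid frame. The area is conserved and the problem is invariant under simultaneous dilations of space and time. By the work of Prokert \cite{Prokert} and of G\"unther and Prokert \cite{GP}, every smooth Jordan domain generates a unique smooth solution on a maximal interval $[0,T)$. In particular, if $T<\infty$, the boundary cannot converge in $C^\infty$ to a smooth embedded curve as $t\to T$. Solutions are analytic at positive times \cite{EP}, and those which start close to a disc are global and converge to a disc \cite{Prokert,GP,FR}. We refer to \cite{MP} for a more recent local theory, in the case of graphs.

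To our knowledge, no theorem describes what may happen at time $T$ for a drop which is far from a disc. The decrease of the perimeter does not, by itself, rule out a corner or the pinching of a neck. The case of cusps has received particular attention. They do form in forced flows without surface tension, while in the exact solutions of \cite{JM,HR,TV} any positive surface tension replaces them with rounded tips. This suggests that a true cusp should never form. Our purpose is to settle these questions for \eqref{stokes}.

We normalize the area to be $\pi$. Let $\D$ be the unit disc, $\T=\partial\D$, and let $f(t,\cdot):\D\to\Omega(t)$ be the conformal map with $f(t,0)=0$ and $f'(t,0)>0$. The frame is specified in paragraph \ref{motion}; at time $0$ its origin is any point of the drop. The initial shape enters our estimates only through
\[
\Lambda:=\sup_{\xi\in\T}\int_\D\frac{1-|z|^2}{|\xi-z|^2}\,|f'(0,z)|^2\,dA(z)\leq\|f'(0,\cdot)\|_{L^\infty}^2,
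\]
where $dA$ is the area measure divided by $\pi$. We set
\[
R(t):=\cosh^2\Big(\frac{t}{20\sqrt{\Lambda}}\Big).
\]

Suppose that a function $F$ is univalent in $\D$ and holomorphic near $\overline\D$. A \emph{double point} of $F$ is a point with two distinct preimages on $\T$, and a \emph{cusp} is a zero of $F'$ on $\T$. By univalence such a zero is simple, so the interior angle there is $2\pi$. After a rigid motion and an analytic change of parameter, the boundary near a cusp is $s\mapsto s^2+iy(s)$ with $y(s)=O(s^3)$. The cusp has \emph{order} $j/2$ if $y(s)-y(-s)$ vanishes at $0$ exactly to order $j$. An ordinary cusp, such as that of the cardioid, has order $3/2$.

\begin{thm}[Classification of singularities]\label{main}
Let $\Omega(0)$ be a smooth Jordan domain of area $\pi$. For $0<t<T$, the map $f(t,\cdot)$ extends holomorphically to $\{|z|<R(t)\}$. If $0<\tau<T$ and $\rho<R(\tau)$, it is bounded on $\{|z|\leq\rho\}$ uniformly in $t\in[\tau,T)$. Moreover, exactly one of the following occurs.
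\begin{enumerate}
\item[\textbf{(i)}] $T=\infty$, and $f(t,z)\to z$ exponentially fast, uniformly for $|z|\leq2$.
\item[\textbf{(ii)}] $T\leq C_0\sqrt\Lambda$, where $C_0$ is an absolute constant, and $f(t,\cdot)$ converges to a limit $f_T$, locally uniformly in $\{|z|<R(T)\}$. The map $f_T$ is univalent in $\D$, and $f_T(\D)$ has area $\pi$. Its double points and cusps form a finite nonempty set, and each cusp has a finite order, which is at least $5/2$.
\end{enumerate}
\end{thm}

\begin{rem}
In case (ii), the parametrized boundary converges in $C^\infty$, and the limit is a connected open set carrying all the fluid. Thus the drop does not break up, and it develops neither a corner nor an outward tip.
\end{rem}

The proof of Theorem \ref{main} has a formal resemblance to the method by which Thirouin \cite{Thirouin} classified the traveling waves of a quadratic Szeg\H{o} equation. He turns the equation into a linear relation between a Hankel operator and an operator built from $D=z\partial_z$ and Toeplitz operators. For the evolution this is a weak Lax pair $\frac{d}{dt}H=YH+HY^*$, and for a traveling wave the semiboundedness of the first-order operator forces $H$ to have finite rank. We observe that the moment equations of \cite{CHK,CT} are such a weak Lax pair, with $Y=-DT_{\bar P}$ and $\re P>0$. Here the sign does not give finite rank, but it gives its quantitative counterpart, an exponential decay of the entries of $H$. Indeed, $Y^*$ generates the composition operators of a Loewner chain. This yields a maximum principle, which bounds $\re P$ from below independently of the regularity of the drop. The description of the limit by cusps and double points is then an elementary case of Sakai's theorem \cite{Sakai}, whereas the exclusion of ordinary cusps uses the dynamics again.

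\vspace{1em}
Our second result shows that neither type of singularity can be removed from the list, and that the exponent $5/2$ is sharp.

\begin{thm}[Formation of singularities]\label{blowup}
Each of the following holds for some solution of \eqref{stokes} with $T<\infty$ and with $f(0,\cdot)$ a polynomial.
\begin{enumerate}
\item[\textbf{(i)}] $f_T$ has no double point and exactly one cusp, of order $5/2$. The curvature at $f(t,1)$ is asymptotic to $-C(T-t)^{-2}$ as $t\to T$, for some $C>0$.
\item[\textbf{(ii)}] $f_T$ has no cusp and exactly one double point.
\end{enumerate}
\end{thm}

As in the construction of splashes for water waves \cite{CCFGG}, we solve backwards from the singular shape. The special role of the order $5/2$ is familiar from Hele-Shaw flows without surface tension \cite{Howison}. The difficulty here is to find a drop whose own surface tension closes the cusp. We achieve this by corrugating the parts of the boundary which tend to open it.

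We do not address multiply connected drops, nor the continuation of the flow after time $T$. We expect the cusps of Theorem \ref{blowup} to be nongeneric, but this remains open.

\vspace{1em}
Section \ref{notations} introduces the operators and derives the weak Lax pair. Theorem \ref{main} is proved in Section \ref{proof_main}, and Theorem \ref{blowup} in Section \ref{formation}. One explicit computation is postponed to Appendix \ref{formulae}.

\section{Notations and preliminaries}\label{notations}

\subsection{Hankel and Toeplitz operators}

Integrals over $\T$ are taken with respect to the normalized Lebesgue measure, and $(a\vert b)=\int_\T a\bar b$. We denote by $\Pi$ and $\Pi_*$ the projectors onto nonnegative and positive frequencies respectively, and by $a_k$ the $k$-th Taylor coefficient of $a$. For holomorphic functions which are smooth on $\overline\D$,
\begin{equation}\label{green}
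(a\vert zb)=\int_\D a'\,\bar b\,dA.
\end{equation}
Toeplitz and Hankel operators are defined by $T_bh=\Pi(bh)$ and $H_fh=\Pi(f\bar h)$, so that $(H_fh)_k=\sum_jf_{j+k}\overline{h_j}$. If $f$ is holomorphic near $\{|z|\leq\rho\}$, $\rho>1$, this formula defines $H_fh$ for every $h$ holomorphic in $\D$. For $\rho^{-1}<r<1<\rho'<\rho$, Cauchy's estimates give
\begin{equation}\label{hankel-bound}
\sup_{|z|\leq\rho'}|H_fh|\leq C(r,\rho,\rho')\sup_{|z|\leq\rho}|f|\,\sup_{|z|\leq r}|h|.
\end{equation}
When $f$ is univalent and $\Phi$ is holomorphic in $\D$ with $\Phi(0)=0$, we put
\[
A_f\Phi:=\Pi_*H_f(\Phi'/f'),\qquad \LL_f\Phi:=\Phi+A_f\Phi.
\]
If $f,\Phi,\Theta$ are holomorphic and smooth on $\overline\D$, and $f'$ does not vanish there, then \eqref{green} yields
\begin{equation}\label{form}
(\LL_f\Phi\vert D\Theta)=2\int_\D\re\Big(\frac{\Phi'}{f'}\Big)f'\,\overline{\Theta'}\,dA.
\end{equation}
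The operator $\LL_f$ does not degenerate in the presence of cusps:

\begin{lemma}\label{injective}
Let $f$ be univalent in $\D$ and holomorphic near $\overline\D$, with $f'(0)>0$. If $\Phi$ is holomorphic in $\D$, $\Phi(0)=0$, $\Phi'(0)\in\R$ and $\LL_f\Phi=0$, then $\Phi=0$.
\end{lemma}

\begin{proof}
By \eqref{hankel-bound}, $\Phi=-A_f\Phi$ is holomorphic near $\overline\D$. The function $h=\Phi'/f'$ has at most simple poles on $\T$, so $h\in L^1(\D)$. The identity $(H_fh\vert D\Phi)=\int_\D f'\,\overline{h\Phi'}\,dA$ holds for the dilates of $h$, hence for $h$. Thus \eqref{form} is valid with $\Theta=\Phi$, and its real part reads $\int_\D(\re h)^2|f'|^2dA=0$. So $h$ is an imaginary constant, and $h(0)$ is real.
\end{proof}

\subsection{The equation of motion in the disc}\label{motion}

We recall the classical reduction of \eqref{stokes} to the disc \cite{Hopper,Richardson,Prokert}. Write $Z$ for a point of $\Omega(t)$ and regard $u$ and $\nu$ as complex numbers. Goursat's representation is
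\[
u=\varphi-Z\overline{\varphi'}-\overline\psi,\qquad p=-4\re\varphi',
\]
where $\varphi,\psi$ are holomorphic and smooth up to the boundary. If $\ell$ is the arclength, the traction is $-2i\partial_\ell(\varphi+Z\overline{\varphi'}+\overline\psi)$, and $-\kappa\nu=i\partial_\ell\nu$. Adding the same constant to $\varphi$ and $\overline\psi$, we obtain
\begin{equation}\label{goursat}
2(\varphi+Z\overline{\varphi'}+\overline\psi)=-\nu,\qquad u=2\varphi+\tfrac12\nu\qquad\text{on }\partial\Omega(t).
\end{equation}
The boundary moves outwards relative to the field $2\varphi$, so a trajectory of this field which starts in $\Omega(0)$ stays in $\Omega(t)$. Take such a trajectory for $f(t,0)$, and set $\Phi:=2\varphi\circ f$. Then $P:=(\partial_tf-\Phi)/Df$ is holomorphic in $\D$. On $\T$ we have $\nu=Df/|f'|$, and the condition $V=u\cdot\nu$ becomes
\[
\re P=a,\qquad a:=\frac1{2|f'|}.
\]
A time-dependent rotation of $z$ makes $P(t,0)$ real. Finally, we choose the rigid frame in which $f(t,0)=0$ and $f'(t,0)>0$. This does not affect $P$, since adding a rigid velocity field to $u$ adds the same field to $2\varphi$. Projecting \eqref{goursat} onto positive frequencies, we arrive at
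\begin{equation}\label{system}
\partial_tf=P\,Df+\Phi,\qquad \LL_f\Phi=-\Pi_*\nu,\qquad P(z)=\int_\T\frac{\xi+z}{\xi-z}\,a(\xi),
\end{equation}
with $\Phi(0)=0$ and $\Phi'(0)\in\R$. Conversely, a smooth family of holomorphic embeddings of $\overline\D$ satisfying \eqref{system} solves \eqref{stokes}, because the first equation in \eqref{goursat} then defines a holomorphic $\psi$.

Since $\Pi_*\nu(z)=\int_\T\frac{2z}{\xi-z}Df(\xi)a(\xi)$, we may also write
\begin{equation}\label{regular}
\partial_tf(z)=\int_\T B(z,\xi)\,a(\xi)-A_f\Phi(z),\qquad B(z,\xi):=Df(z)+2z\,\frac{Df(z)-Df(\xi)}{\xi-z}.
\end{equation}
The kernel $B$ is holomorphic in both variables on any disc where $f$ is. If $\xi\neq0$ is a zero of $f'$, then
\begin{equation}\label{B-zero}
B(z,\xi)=Df(z)\,\frac{\xi+z}{\xi-z},\qquad D_zB(\xi,\xi)=-D^3f(\xi).
\end{equation}
The last equality follows by expanding at $z=\xi e^s$, where the fraction equals $-\coth(s/2)$.

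\subsection{A weak Lax pair}

For a solution of \eqref{system}, let $d\mu_t:=|f'(t,z)|^2dA$ and $w:=H_f(Df)$. By \eqref{green},
\begin{equation}\label{moments}
w_k=\int_\D\bar z^k\,d\mu_t,\qquad (v_1\vert H_wv_2)=\int_\D v_1v_2\,d\mu_t,
\end{equation}
for $v_1,v_2$ holomorphic and smooth on $\overline\D$. For $0\leq s\leq t<T$, define $g_{s,t}$ by Loewner's equation
\[
\partial_tg_{s,t}=-g_{s,t}\,P(t,g_{s,t}),\qquad g_{s,s}(z)=z.
\]
As $\re P>0$, these are holomorphic self-maps of $\D$ which fix $0$ and are smooth on $\overline\D$. We write $g_t:=g_{0,t}$ and $C_tv:=v\circ g_t$.

\begin{thm}\label{lax}
Let $Y:=-DT_{\bar P}$. As forms on holomorphic functions which are smooth on $\overline\D$,
\[
\frac{d}{dt}H_w=YH_w+H_wY^*,\qquad\text{and}\qquad H_{w(t)}=C_t^*H_{w(0)}C_t.
\]
In particular, for every harmonic function $v$ which is smooth on $\overline\D$,
\begin{equation}\label{transport}
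\int_\D v\,d\mu_t=\int_\D v\circ g_t\,d\mu_0.
\end{equation}
\end{thm}

\begin{proof}
Let $v$ be holomorphic and smooth on $\overline\D$. From \eqref{system},
\[
\partial_t|f'|^2=\dv(|f'|^2zP)+2\re(\Phi'/f')\,|f'|^2.
\]
Integrate this against $v\,dA$. By the divergence theorem, the first term gives $\int_\T v|f'|-\int_\D P\,Dv\,d\mu_t$. By \eqref{form} with $\Theta'=vf'$, the second gives $-(v\,Df\vert\nu)=-\int_\T v|f'|$. We recover the moment equations of \cite{CHK,CT},
\begin{equation}\label{moment-eq}
\frac d{dt}\int_\D v\,d\mu_t=-\int_\D P\,Dv\,d\mu_t.
\end{equation}
Since $Y^*=-PD$ is a derivation, the choice $v=v_1v_2$ proves the first identity. Next, $v_s:=v\circ g_{s,t}$ satisfies $\partial_sv_s=P(s,\cdot)Dv_s$, so $\int_\D v_s\,d\mu_s$ is independent of $s$ by \eqref{moment-eq}. This is \eqref{transport} for holomorphic $v$, and it gives the second identity. The harmonic case follows by conjugation.
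\end{proof}

\section{Proof of the main theorem}\label{proof_main}

Throughout this section $f$ solves \eqref{system} on $[0,T)$, and each $\mu_t$ is a probability measure.

\subsection{Uniform analyticity}

\paragraph{A maximum principle.} The identity \eqref{transport} controls $f'$ up to the boundary, with a loss of only half a power of the distance.

\begin{lemma}\label{max}
For $0\leq t<T$ and $z\in\D$, we have $(1-|z|)\,|f'(t,z)|^2\leq18\Lambda$.
\end{lemma}

\begin{proof}
Let $v\geq0$ be harmonic and smooth on $\overline\D$. Represent $v\circ g_t$ as the Poisson integral of its boundary values. By \eqref{transport} and the definition of $\Lambda$,
\[
\int_\D v\,d\mu_t\leq\Lambda\int_\T v\circ g_t=\Lambda\,v(0).
\]
By dilation and Fatou's lemma, this extends to $v(\zeta)=(1-|\zeta|^2)/|\xi-\zeta|^2$, $\xi\in\T$. Let $d=1-|z|$ and choose $\xi$ with $|\xi-z|=d$. On the disc of centre $z$ and radius $d/2$ we have $v\geq2/(9d)$. By subharmonicity, the $\mu_t$-measure of this disc is at least $d^2|f'(t,z)|^2/4$. The lemma follows.
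\end{proof}

\paragraph{The Loewner chain leaves the boundary.} The function $1/(2|f'|)$ is subharmonic in $\D$ and equals $\re P$ on $\T$. Hence
\[
\re P(t,z)\geq\frac1{2|f'(t,z)|}\geq\frac{\sqrt{1-|z|}}{10\sqrt\Lambda}.
\]
For $0<|z|<1$, write $|g_t(z)|=\cosh^{-2}\theta(t)$ with $\theta>0$. As $\partial_t\log|g_t|=-\re P(t,g_t)$, the last inequality says that $\theta'\geq1/(20\sqrt\Lambda)$. Therefore, using \eqref{moments} and \eqref{transport},
\begin{equation}\label{decay}
\sup_\D|g_t|\leq R(t)^{-1},\qquad |w_k(t)|\leq R(t)^{-k}\quad\text{for all }k\geq0.
\end{equation}

\paragraph{Continuation of $f$.} We use Koebe's distortion theorem \cite{Pommerenke}: a univalent function on $\D$ satisfies
\[
\frac{1-|z|}{(1+|z|)^3}\leq\Big|\frac{f'(z)}{f'(0)}\Big|\leq\frac{1+|z|}{(1-|z|)^3}.
\]
Fix $t>0$ and set $r=1/R(t)$. Jensen's inequality and \eqref{transport}, applied to $v=\log|f'(t,\cdot)|^2$, give
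\[
0\leq\int_\D|f'|^2\log|f'|^2\,dA\leq\max_{|z|\leq r}\log|f'|^2.
\]
Consequently,
\begin{equation}\label{radius}
f'(t,0)\geq\frac{(1-r)^3}{1+r}\geq(1-r)^4.
\end{equation}
On $\T$, decompose $f\,\overline{Df}=w+\bar b$, where $b=\Pi_*(\bar f\,Df)$. Since $\sum_jj|f_j|^2=1$, the Cauchy--Schwarz inequality gives $|b_k|=|\sum_j(j+k)f_{j+k}\overline{f_j}|\leq\sqrt{k+1}$. Consider the formula
\[
f(z)=\frac{w(z)+\overline{b(1/\bar z)}}{\overline{Df(1/\bar z)}}.
\]
It holds on $\T$. By \eqref{decay}, its right-hand side is holomorphic for $1<|z|<R(t)$ and continuous up to $\T$, so it continues $f$ to $\{|z|<R(t)\}$. For $1<\rho<R(t)$, the lower distortion bound and \eqref{radius} yield
\begin{equation}\label{uniform}
\sup_{|z|\leq\rho}|f(t,z)|\leq\frac{8\rho}{(1-r)^4(1-\rho^{-1})}\Big(\frac1{1-r\rho}+\sum_{k\geq1}\frac{\sqrt{k+1}}{\rho^k}\Big).
\end{equation}
This bound decreases with $t$, which proves the first assertions of Theorem \ref{main}.

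\subsection{The limit shape}

\paragraph{Large times.} By \eqref{radius}, $\|f-z\|_{L^2(\T)}^2\leq(1-f_1)^2+1-f_1^2\leq8r$. If $R(t)\geq5$, then \eqref{uniform} bounds $f$ on $\{|z|\leq4\}$ by an absolute constant. The $k$-th coefficient of $f-z$ is thus at most $C\min(r^{1/2},4^{-k})\leq Cr^{1/8}4^{-3k/4}$, and
\[
\sup_{|z|\leq2}|f(t,z)-z|\leq CR(t)^{-1/8}.
\]
This proves (i) when $T=\infty$. It also provides an absolute constant $C_0$ such that
\begin{equation}\label{late}
\sup_{\overline\D}|f'(t,\cdot)-1|\leq\tfrac12\qquad\text{if }C_0\sqrt\Lambda\leq t<T.
\end{equation}
In the rest of this section we suppose that $T<\infty$.

\paragraph{The limit exists.} For $z\in\D$, the point $g_t(z)$ stays in the disc of radius $|z|$, where both $|P|$ and $\re P$ are comparable to $P(t,0)$. If $\int_0^TP(t,0)\,dt$ is finite, $g_t(z)$ converges as $t\to T$. If it is infinite, $g_t(z)\to0$. In both cases, \eqref{transport} shows that $\int_\D v\,d\mu_t$ converges for every harmonic polynomial $v$.

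By \eqref{uniform}, the maps $f(t,\cdot)$ form a normal family on each disc of radius less than $R(T)$ as $t\to T$. Let $F$ and $\tilde F$ be two limit points. They are univalent in $\D$ by \eqref{radius} and Hurwitz's theorem, and
\[
\int_\D v\,(|F'|^2-|\tilde F'|^2)\,dA=0
\]
for every harmonic polynomial $v$. By dilation, the same holds for the integrable harmonic function $v=\log|F'/\tilde F'|$. The integrand is then nonnegative, so $|F'|=|\tilde F'|$, and $F=\tilde F$ by the normalization at $0$.

Hence $f(t,\cdot)$ has a limit $f_T$, and $f_T(\D)$ has area $\pi$. Since $T$ is maximal, $f_T$ has a double point or a cusp. By \eqref{late}, this forces $T\leq C_0\sqrt\Lambda$.

\paragraph{The singular set is finite.} Let $M$ be the set of preimages on $\T$ of double points, and let $U$ be the open set of those $\xi\in\T$ for which $f_T(\xi)$ is interior to $f_T(\overline\D)$. The image of $\D$ fills an angle $\pi$ at a regular point of $\T$ and an angle $2\pi$ at a cusp. By univalence, a double point therefore has exactly two preimages, and both are regular.

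We claim that every accumulation point $\xi$ of $M$ lies in $U$. Take distinct points $\xi_j\to\xi$ and $\xi_j'\neq\xi_j$ with $f_T(\xi_j)=f_T(\xi_j')$, and assume that $\xi_j'\to\xi'$. If $\xi'\neq\xi$, two regular analytic arcs meet along a convergent sequence of points. They coincide locally, and the domain fills both sides, so $\xi\in U$. If $\xi'=\xi$, then $\xi$ is a cusp whose function $y$ satisfies $y(s)=y(-s)$ along a sequence tending to $0$. Thus $y$ is even. In that case the domain fills a slit neighbourhood of the tip, and again $\xi\in U$.

Every regular point of $U$ belongs to $M$, so the claim shows that $U$ is closed. Since $f_T(\D)$ is bounded, $U\neq\T$, and therefore $U$ is empty. It follows that $M$ is finite and that each of the finitely many cusps has finite order.

\subsection{Ordinary cusps do not form}

The next proposition completes the proof of Theorem \ref{main}.

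\begin{prop}
No cusp of $f_T$ has order $3/2$.
\end{prop}

\begin{proof}
Let $\xi_0,\dots,\xi_m$ be the cusps, and set $\beta:=\re(D^3f_T/D^2f_T)(\xi_0)$.

\step{First step.} If $\xi_0$ has order $3/2$, then $\beta>0$.

Near $\zeta=0$ we can write
\[
f_T(\xi_0e^{i\zeta})-f_T(\xi_0)=-\tfrac12D^2f_T(\xi_0)\,\sigma(\zeta)^2,\qquad \sigma(\zeta)=\zeta+\frac i6\frac{D^3f_T}{D^2f_T}(\xi_0)\,\zeta^2+O(\zeta^3).
\]
For real $\zeta$, $\im\sigma^2=\beta\zeta^3/3+O(\zeta^4)$, so the order is $3/2$ exactly when $\beta\neq0$. The disc corresponds locally to $\im\sigma>\frac\beta6(\re\sigma)^2+O(|\re\sigma|^3)$. If $\beta<0$, this region contains pairs $\pm\sigma$, contrary to univalence.

\step{Second step.} $A_f\Phi$ is bounded in a fixed neighbourhood of $\overline\D$ as $t\to T$.

Fix $1<\rho<R(T)$ and $\rho^{-1}<r<r'<1$. By \eqref{hankel-bound}, $A_f\Phi$ is bounded near $\overline\D$ by a constant times $S(t):=\sup_{|z|\leq r'}|\Phi|$. Suppose that $S\to\infty$ along a sequence of times tending to $T$. Since $|\nu|=1$, the function $\Pi_*\nu$ is locally bounded in $\D$, uniformly in $t$. The equation $\Phi=-\Pi_*\nu-A_f\Phi$ then shows that a subsequence of $\Phi/S$ converges locally uniformly in $\D$. Its limit is nonzero, has real derivative at $0$, and is annihilated by $\LL_{f_T}$. This contradicts Lemma \ref{injective}.

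\step{Third step.} The motion of the critical points.

Assume that $\beta>0$. For $t$ close to $T$, $f'(t,\cdot)$ has one simple zero $z_j(t)$ near $\xi_j$, with $|z_j|>1$ and $z_j\to\xi_j$. Equation \eqref{regular}, integrated in time, extends analytically to a fixed neighbourhood of $\overline\D$. Differentiating $Df(t,z_0(t))=0$ and using the second step, we find
\[
\frac d{dt}\log|z_0|=\int_\T e(t,\xi)\,a(\xi)+O(1),\qquad e(t,\xi):=-\re\frac{D_zB(z_0,\xi)}{D^2f(z_0)}.
\]
The function $e(t,\cdot)$ is uniformly bounded and Lipschitz near $\T$. By \eqref{B-zero}, $e(t,z_0)\to\beta$, and for $j\geq1$,
\[
e(t,z_j)=\frac{|z_0|^2-|z_j|^2}{|z_j-z_0|^2}\geq-C(|z_j|-1).
\]
On a small arc around $\xi_j$, $j\geq1$, we thus have $e\geq-C|\xi-z_j|$ and $a\leq C/|\xi-z_j|$. These arcs give a contribution which is bounded from below. Away from the cusps, $ea$ is bounded. On a small arc around $\xi_0$ we have $e\geq\beta/2$, and the integral of $a$ tends to $+\infty$ by Fatou's lemma. So $\log|z_0|$ is increasing near $T$. This is impossible, since it is positive and tends to $0$.
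\end{proof}

\section{Formation of cusps and of double points}\label{formation}

All power series in this section have real coefficients. We denote by $\PP_N$ the space of real polynomials of degree at most $N$ vanishing at $0$, with the norm $\|\cdot\|$ of $L^2(\T)$.

\subsection{The flow on polynomials}

Let $f\in\PP_N$ with $f'(0)>0$. For any power series $\Phi$ vanishing at $0$, the coefficient formula for $H_f$ defines $A_f\Phi\in\PP_N$. It involves only $\Phi_1,\dots,\Phi_N$ and depends smoothly on $f$. So $\LL_f$ is invertible on such series as soon as it is injective on $\PP_N$. By Lemma \ref{injective}, this is the case in a neighbourhood of any univalent $f$.

In such a neighbourhood, and as long as $f'\neq0$ on $\overline\D$, we use $a(\bar\xi)=a(\xi)$ to rewrite \eqref{regular} as an ordinary differential equation on $\PP_N$:
\begin{equation}\label{ode}
\frac{df}{dt}=X(f):=\int_\T\frac{W(f,\xi)}{2|f'(\xi)|},
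\end{equation}
where
\[
W(f,\xi):=\frac{B(\cdot,\xi)+B(\cdot,\bar\xi)}2+A_f\LL_f^{-1}\Big(\sum_{k\geq1}2\re\big(\bar\xi^kDf(\xi)\big)z^k\Big)\in\PP_N.
\]
The function $W$ remains smooth in $(f,\xi)$ when a zero of $f'$ crosses $\T$.

\begin{defn}
A polynomial $f\in\PP_N$ with $f'(0)>0$ is \emph{cuspidal} if it is injective on $\overline\D$, its only cusp is $z=1$, and $\im f(e^{ix})=O(x^5)$.
\end{defn}

For such a polynomial $Df(1)=D^3f(1)=0$, so \eqref{B-zero} shows that $W(f,\xi)'(1)$ vanishes at $\xi=1$. Here the prime is the derivative in $z$. Therefore
\[
K(f):=\int_\T\frac{W(f,\xi)'(1)}{2|f'(\xi)|}
\]
has a bounded integrand. This number is the speed at which the cusp opens. We compute it by duality, as one does for stress intensity factors in elasticity \cite{Bueckner}.

\begin{lemma}\label{dual}
Let $f$ be cuspidal, $\Theta_*:=z/(z-1)$ and $\Theta_f:=\LL_f^{-1}\Theta_*$. Then
\[
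K(f)=\int_\T\re(\bar\nu\,D\Theta_f)=\int_\T\re\Big(\frac{\Theta_f'}{f'}\Big)|f'|,
\]
and the integrand is bounded.
\end{lemma}

\begin{proof}
Write $\Theta_f=\Theta_*+Q$, where $Q\in\PP_N$ and $\LL_fQ=-A_f\Theta_*$. On $\T\setminus\{1\}$ we have $D\Theta_*(\xi)=|1-\xi|^{-2}$ and
\[
D_zB(1,\xi)=D^2f(1)\frac{\xi+1}{\xi-1}+\frac{2Df(\xi)}{|1-\xi|^2}.
\]
The first term is imaginary. So the contribution of $B$ to $K(f)$ is $\int_\T\re(\bar\nu\,D\Theta_*)$, whose integrand is bounded because $\re Df(e^{ix})=O(x^4)$.

Put $\langle\Phi,\Theta\rangle:=\sum_kk\Phi_k\Theta_k$ when one of the two series is a polynomial. The operator $A_f$ is symmetric for this pairing, since $\langle A_f\Phi,\Theta\rangle=\sum_kf_k\,(z\Phi'\Theta'/f')_k$. With $\Xi:=\LL_f^{-1}\Pi_*\nu$, the remaining contribution to $K(f)$ is
\[
(A_f\Xi)'(1)=-\langle A_f\Xi,\Theta_*\rangle=\langle\Xi,\LL_fQ\rangle=\langle\Pi_*\nu,Q\rangle=\int_\T\re(\bar\nu\,DQ).\qedhere
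\]
\end{proof}

\subsection{A cusp which closes}

\begin{prop}\label{closing}
There is a cuspidal polynomial $f_*$ with $K(f_*)<0$, $f_*''(1)<0$, and $\im f_*(e^{ix})=\varepsilon x^5+O(x^7)$ for some $\varepsilon>0$.
\end{prop}

\begin{proof}
We start from
\begin{equation}\label{quartic}
F_\varepsilon(z)=14z-14z^2+6z^3-z^4+\varepsilon(5z-4z^2+z^3).
\end{equation}
By Appendix \ref{formulae}, for small $\varepsilon>0$ the polynomial $F:=F_\varepsilon$ is cuspidal, $F''(1)=-4-2\varepsilon$, $\im F(e^{ix})=\varepsilon x^5+O(x^7)$, and the real part of
\[
h:=\Theta_F'/F'
\]
is negative on some arc of $\T$. We fix such an $\varepsilon$, and corrugate the boundary where $\re h>0$.

\step{First step.} Choice of the amplitude.

For $0\leq r<1$, let $c(r):=(1-r^2)\int_\T|1-r\xi|^{-1}$. This function is continuous, $c(0)=1$, and $0<c(r)\leq\sqrt{1-r^2}$ by the Cauchy--Schwarz inequality. Approximating the indicator function of $\{\re h>0\}$, we find a continuous even function $\chi:\T\to[0,1)$, vanishing near $1$, such that $\int_\T c(\chi)\,|F'|\re h<0$.

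Write $b^\sharp(z):=b(1/z)$, so that $b^\sharp=\bar b$ on $\T$, and set $E:=F'(F')^\sharp$. On $\T$, $E$ vanishes only at $1$, to second order. Approximate $\chi/E^3$ uniformly by a cosine polynomial, then multiply by $E^3$ and by a large power of $z$. We obtain a real polynomial $\eta$, divisible by $(z^3E)^3$, such that
\begin{equation}\label{amplitude}
\|\eta\|_{L^\infty}<1,\qquad\int_\T c(|\eta|)\,|F'|\re h<0.
\end{equation}
The denominator of $h$ divides $(1-z)^2F'$, so $E^2h$ and $E^2h^\sharp$ are Laurent polynomials. We define
\[
G:=\eta\,DF,\qquad f:=F-\frac{z^nG}n,\qquad N:=n+\deg G.
\]
In what follows $n$ is large, and constants do not depend on $n$.

\step{Second step.} $f$ is cuspidal.

We have $Df=DF\,(1-\eta_nz^n)$, where $\eta_n:=\eta+\frac1nDG/DF$ is a polynomial divisible by $(z^3E)^2$, and $\|\eta_n\|_{L^\infty}\leq\theta$ for some fixed $\theta<1$. So $1$ is the only zero of $f'$ on $\T$. Since $G=O(x^7)$ at $z=e^{ix}$, we have $f''(1)=F''(1)$ and, uniformly in $n$,
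\[
\im f(e^{ix})=\varepsilon x^5+O(x^7),\qquad\partial_x\re f(e^{ix})=(4+2\varepsilon)x+O(x^2).
\]
Thus $f$ is injective on a fixed arc around $1$. It is also injective on a fixed arc around any other point of $\T$, because the arguments of $Df$ and $DF$ differ by at most $\arcsin\theta<\pi/2$. As $f\to F$ uniformly, $f$ is injective on $\T$ for large $n$, hence on $\overline\D$ by the argument principle.

\step{Third step.} An approximation of $\Theta_f$.

Let $\tilde\Theta:=\Theta_F+\frac1nz^nGh^\sharp$. The added term belongs to $\PP_N$. We compute
\begin{equation}\label{approx}
\frac{\tilde\Theta'}{f'}=\frac{h+\lambda_nz^n}{1-\eta_nz^n},\qquad\lambda_n:=\eta h^\sharp+\frac1n\frac{D(Gh^\sharp)}{DF}.
\end{equation}
By the divisibility of $\eta$, the functions $\lambda_n$, $\eta_nh$ and $\eta_nh^\sharp$ are all of the form $b_1+b_2/n$ with fixed Laurent polynomials $b_1,b_2$. The Taylor series of $\tilde\Theta'/f'$ is $h+z^n\sigma_n+O(z^{2n-C})$, where $\sigma_n:=\lambda_n+\eta_nh$. For any power series $b$,
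\begin{equation}\label{shifted}
(H_{z^nG}\,b)_k=(G^\sharp b)_{n-k},
\end{equation}
while $H_Fb$ involves only $b_0,\dots,b_4$. Since $G^\sharp h$ is a Laurent polynomial, we get for large $n$
\[
A_f\tilde\Theta=A_F\Theta_F-\frac{z^nGh^\sharp}n-\frac{r_n}n,\qquad r_n:=\Pi_*(G\sigma_n^\sharp).
\]
Here $r_n$ is bounded in a fixed finite-dimensional space. Hence $\LL_f\tilde\Theta=\Theta_*-r_n/n$, that is,
\begin{equation}\label{error}
\Theta_f=\tilde\Theta+\tfrac1n\LL_f^{-1}r_n.
\end{equation}

\step{Fourth step.} $\|D\LL_f^{-1}r_n\|$ is bounded.

On $\PP_N$ we have $\LL_f=\LL_F+S_n$, with $S_n\Phi:=-\frac1n\Pi_*H_{z^nG}(\Phi'/f')$. The Laurent polynomial $\omega:=G^\sharp/DF$ satisfies $|\omega|=|\eta|$ on $\T$, and
\[
G^\sharp\,\Phi'/f'=\omega\,D\Phi\,(1+\eta_nz^n+\eta_n^2z^{2n}+\cdots).
\]
Insert this into \eqref{shifted}, with $k\geq1$. The second term only involves a bounded number of the first coefficients of $\Phi$, and the subsequent terms do not contribute. Thus
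\begin{equation}\label{Sn}
\|S_n\Phi\|\leq\frac{\|\eta\|_{L^\infty}}n\|D\Phi\|+\frac Cn\|\Phi\|.
\end{equation}
As $\|D\Phi\|\leq N\|\Phi\|$ and $N/n\to1$, we have $\|S_n\|\leq\theta$ for large $n$, after increasing $\theta<1$. Moreover $\LL_F^{-1}=I+A'$, where $A'$ is a fixed bounded operator with range in $\PP_4$. By \eqref{Sn},
\[
\LL_f\LL_F^{-1}=I+S_n+S_nA',\qquad\|S_nA'\|=O(1/n),
\]
so $\LL_f^{-1}$ is uniformly bounded on $\PP_N$. Now write
\[
\LL_f^{-1}r_n=\LL_F^{-1}r_n-\LL_f^{-1}S_n\LL_F^{-1}r_n.
\]
The first term is bounded in a fixed finite-dimensional space. The second belongs to $\PP_N$ and has norm $O(1/n)$, by \eqref{Sn} again. Both have bounded derivative in $L^2$.

\step{Fifth step.} The limit of $K(f)$.

Lemma \ref{dual}, \eqref{error} and the fourth step give $K(f)=\int_\T\re(\tilde\Theta'/f')|f'|+O(1/n)$. Uniformly on $\T\setminus\{1\}$, we have $\lambda_n=\eta\bar h+O(1/n)$ and $\eta_n\bar h=\eta\bar h+O(1/n)$, whence
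\[
\re\big[(h+\lambda_nz^n)(1-\overline{\eta_nz^n})\big]=(1-|\eta|^2)\re h+O(1/n).
\]
Using \eqref{approx} and averaging over the fast phase $z^n$, we conclude that
\[
K(f)=\int_\T\frac{1-|\eta|^2}{|1-\eta z^n|}\,|F'|\re h+O(1/n)\ \longrightarrow\ \int_\T c(|\eta|)\,|F'|\re h.
\]
The limit is negative by \eqref{amplitude}, so we may take $f_*=f$ with $n$ large.
\end{proof}

\begin{rem}
At the scale $1/n$, the corrugated boundary is a trochoid, and $(1-|\eta|^2)/|1-\eta z^n|^2$ is the stress concentration factor known for such surfaces in elasticity \cite{CG}. The number $c(|\eta|)$ plays the role of an effective surface tension.
\end{rem}

\subsection{The two singular solutions}

\begin{proof}[Proof of Theorem \ref{blowup}]
Fix $f_*\in\PP_N$ as in Proposition \ref{closing}, and let $K:=K(f_*)<0$. For $f\in\PP_N$, define a polynomial $\gamma_f$ by
\[
\im f(e^{ix})=\gamma_f(s)\sin x,\qquad s=1-\cos x.
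\]
The map $f\mapsto\gamma_f$ is a linear isomorphism onto the polynomials of degree less than $N$. We set $\delta:=\gamma_f(0)=f'(1)$. We have $\gamma_{f_*}(s)=s^2q(s)$ with $q>0$ on $[0,2]$: indeed $q(0)=4\varepsilon$, $f_*'(-1)\neq0$, and $f_*$ is injective on $\T$ and commutes with conjugation.

Let $f$ be close to $f_*$ in $\PP_N$. The map $x\mapsto f(e^{ix})$ is injective on $[0,\pi]$. Near $x=0$, this is because its real part is even and strictly convex, and elsewhere $f_*$ is an injective immersion. So the double points of $f$ on $\T$ correspond to the zeros of $\gamma_f$ in $(0,2)$. If $\delta>0$, then $f'$ has no zero in $\overline\D$, because $f_*''(1)<0$, and $|f'(e^{ix})|$ is comparable to $\delta+|x|$ for $|x|\leq\pi$. In particular, $f$ is an embedding of $\overline\D$ if $\gamma_f>0$ on $[0,2]$.

For $f$ close to $f_*$ with $\delta>0$, we claim that
\begin{equation}\label{speed}
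\|X(f)\|\leq C\log\frac1\delta,\qquad\gamma_{X(f)}(s)=K+o(1)+O\Big((\|f-f_*\|+s)\log\frac1\delta\Big),
\end{equation}
where $o(1)$ tends to $0$ as $f\to f_*$. The first bound holds because $\int_\T|f'|^{-1}\leq C\log(1/\delta)$. For the second, replace $\gamma_{W(f,\xi)}(s)$ in \eqref{ode} with $\gamma_{W(f_*,\xi)}(0)$, at the cost of the last term. This function of $\xi$ is smooth and vanishes at $\xi=1$, so dominated convergence applies to the remaining integral.

\vspace*{1ex}
\noindent\emph{Proof of (i).} Let $\mathcal W:=\{0<\delta\leq\delta_0,\ \|f-f_*\|\leq\sqrt\delta\}$. If $\delta_0$ is small, \eqref{speed} gives $2K\leq d\delta/dt\leq K/2$ on $\mathcal W$. Solve \eqref{ode} backwards in time from $f_*+\delta_jz$, where $\delta_j\downarrow0$. While the trajectory lies in $\mathcal W$, we have $\|df/d\delta\|\leq C\log(1/\delta)$, and so
\begin{equation}\label{trap}
\|f-f_*\|\leq C\delta\log(1/\delta)<\sqrt\delta.
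\end{equation}
It therefore stays in $\mathcal W$ until $\delta=\delta_0$, which takes a time $T_j$ comparable to $\delta_0$. Along a subsequence, the endpoints converge and $T_j\to T>0$. By continuous dependence, the forward solution issued from the limiting endpoint exists on $[0,T)$, satisfies \eqref{trap}, and has $\delta(t)$ comparable to $T-t$. Thus $f(t)\to f_*$, and $\delta(t)\sim|K|(T-t)$ by \eqref{speed}. For $s\in[0,2]$,
\[
\gamma_{f(t)}(s)\geq\delta+s^2\min q-Cs\,\delta\log(1/\delta)>0,
\]
provided $\delta_0$ is small enough. So $f(t)$ is an embedding of $\overline\D$ for every $t<T$, and it solves \eqref{stokes}. The limit $f_*$ has no double point, and its only cusp has order $5/2$. The curvature at $f(t,1)$ is
\[
\frac{D^2f(t,1)}{\delta(t)^2}\sim\frac{f_*''(1)}{K^2(T-t)^2}.
\]

\vspace*{1ex}
\noindent\emph{Proof of (ii).} For small $s_0>0$, define $f^0\in\PP_N$ by $\gamma_{f^0}(s)=(s-s_0)^2q(s)$. Then $\|f^0-f_*\|=O(s_0)$ and $\delta=s_0^2q(0)>0$. So $f^0$ has no critical point in $\overline\D$ and exactly one double point. By \eqref{speed}, $\gamma_{X(f^0)}<K/2$ on $[0,2s_0]$ if $s_0$ is small. Let $f(t)$ solve \eqref{ode} with $f(0)=f^0$. For small $t<0$ we have $\gamma_{f(t)}>\gamma_{f^0}\geq0$ on $[0,2s_0]$, and $\gamma_{f(t)}>0$ on $[2s_0,2]$ by continuity. These maps are embeddings, and a translation in time gives the required solution.
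\end{proof}

\appendix
\section*{Appendix}
\section{Formulae for the quartic polynomials}\label{formulae}

Let $F_\varepsilon$ be given by \eqref{quartic}, with $\varepsilon\geq0$. For $z=e^{ix}$ and $s=1-\cos x$, direct expansion gives
\[
\im F_\varepsilon=(4\varepsilon s^2+8s^3)\sin x,\qquad
\re\big(DF_\varepsilon\,\overline{F_\varepsilon}\big)=20\varepsilon(5+2\varepsilon)s^2+20(14+5\varepsilon)s^3.
\]
Also $F_\varepsilon(1)>0>F_\varepsilon(-1)$, $F_\varepsilon'(1)=0$ and $F_\varepsilon''(1)=-4-2\varepsilon$. The first formula shows that the boundary curve winds once around $0$. The second shows that its argument is strictly increasing and that $F_\varepsilon'\neq0$ on $\T\setminus\{1\}$. So $F_\varepsilon$ is cuspidal.

For $\varepsilon=0$, let $h=\Theta_{F_0}'/F_0'$. The first four coefficients of the equation $\LL_{F_0}\Theta_{F_0}=\Theta_*$ give
\[
\left\lbrace\begin{aligned}
28h_0-14h_1+6h_2-h_3&=-1,\\
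-28h_0+13h_1-h_2&=-1,\\
36h_0-31h_1+14h_2&=-3,\\
-4h_0+9h_1-14h_2+7h_3&=-2.
\end{aligned}\right.
\]
The solution is $(h_0,h_1,h_2,h_3)=-\frac1{709}(76,259,530,973)$. It follows that
\[
\Theta_{F_0}=\frac z{z-1}-\frac{355z+40z^2-197z^3+76z^4}{709},
\]
and on $\T\setminus\{1\}$,
\[
|F_0'|^2\re h=\re\big(D\Theta_{F_0}\,\overline{DF_0}\big)=\frac{28}{709}(1-\cos x)(247-259\cos x).
\]
This is negative when $247/259<\cos x<1$. Since $\Theta_{F_\varepsilon}-\Theta_*\in\PP_4$ depends continuously on $\varepsilon$, the function $\re(\Theta_{F_\varepsilon}'/F_\varepsilon')$ is still negative on an arc for small $\varepsilon>0$.

\end{document}
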